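\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[british]{babel}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcounter{stepctr}[section]
\newcommand{\step}[1]{\par\medskip\refstepcounter{stepctr}\noindent\textbf{Step \thestepctr: #1.}\par}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\II}{\mathrm{I}}
\newcommand{\ka}{\kappa}
\newcommand{\sg}{\sigma}
\newcommand{\La}{\Lambda}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bu}{\mathbf{u}}

\begin{document}
\title[Exponential sums over small subgroups]{Exponential sums over small subgroups beyond the $\log\log p$ barrier}
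\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a subgroup of $\F_p^\times$ of size $p^\ka$ has Fourier decay $p^{-\tau}$ with $\tau=\exp(-\ka^{-1/2-o(1)})$. This gives equidistribution below Bourgain's threshold $p^{C/\log\log p}$.
\end{abstract}
\maketitle

\section{Introduction}
Our main result is the following estimate, in which $e_p(x)=e^{2\pi ix/p}$.

\begin{theorem}\label{thm.main}
There is an absolute constant $C$ with the following property. Let $p$ be prime, let $0<\ka\leq1$, and let $\Gamma$ be a subgroup of $\F_p^\times$ with $|\Gamma|\geq p^\ka$. Then
\[
 \max_{a\in\F_p^\times}\Big|\sum_{g\in\Gamma}e_p(ag)\Big|\leq2|\Gamma|p^{-\tau},
 \qquad \tau=\exp\big(-C\ka^{-1/2}\log^2(2/\ka)\big).
\]
\end{theorem}

The bound is uniform in $\ka$. It shows that the sums are $o(|\Gamma|)$ as soon as
\[
 \log|\Gamma|\geq C'\,\frac{(\log\log\log p)^4}{(\log\log p)^2}\,\log p .
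\]

That some $\tau(\ka)>0$ exists is the theorem of Bourgain, Glibichuk and Konyagin \cite{BGK}. Bourgain \cite{Bou09} obtained $\tau=\exp(-C/\ka)$, and with it cancellation for $|\Gamma|\geq p^{C/\log\log p}$; see \cite{Shk} for explicit constants. We know of no later improvement other than in the value of $C$. Each round of the standard argument doubles the number of summands and gains a bounded power of $|\Gamma|$, and this remains so if one uses Lewko's sharp incidence theorem \cite{Lew}. We show that a round can gain a power close to $\ka^{-1/2}$ whilst multiplying the number of summands by $O(1/\ka)$. The truth is expected to be polynomial in $\ka$, and we do not reach this.

Estimates of this kind drive asymmetric sum-product theorems. Bourgain \cite{Bou05} used one to show that $A+B$ and $AC$ cannot both be small in $\F_p$, even when $B$ and $C$ are far smaller than $A$. O'Regan \cite{OR} recently carried that argument over to the discretised setting. In both proofs the gain is limited by the decay exponent, which is what led us to Theorem \ref{thm.main}. For subgroups the consequence is immediate.

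\begin{corollary}\label{cor.asym}
With $\Gamma$ and $\tau$ as above, all non-empty $A,B\subset\F_p$ satisfy
\[
 |A+B|\,|A\Gamma|\geq\tfrac14|A|^2\min\{|B|,\ p/|A\Gamma|,\ p^\tau\}.
\]
\end{corollary}

For Waring's problem in subgroups containing $2$ we do obtain a polynomial bound.

\begin{theorem}\label{thm.waring}
There is an absolute constant $C$ such that, if $\Gamma$ is a subgroup of $\F_p^\times$ with $2\in\Gamma$ and $|\Gamma|\geq p^\ka$, then every element of $\F_p^\times$ is a sum of at most $(2/\ka)^C$ elements of $\Gamma$.
\end{theorem}

The earlier bounds, which apply to general subgroups, are exponential in $1/\ka$ \cite{GK} or grow with $p$ \cite{Kon}.

The first ingredient of our proofs is a Freiman-type theorem for random variables that are almost invariant under many powers of $2$ (Proposition \ref{prop.two}). It uses the entropy method of Gowers, Green, Manners and Tao \cite{GGMT}, with invariance in place of torsion. A qualitative relative is the convolution theorem of Lindenstrauss, Meiri and Peres \cite{LMP}.

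The second ingredient is a way of manufacturing this invariance for an arbitrary subgroup. If the large spectrum of $\Gamma$ grows slowly, then $\Gamma$ satisfies a short additive relation. The Frobenius congruence, used in the spirit of Dobrowolski \cite{Dob}, turns that relation into a long progression $u,2u,4u,\dots$ of short sums of elements of $\Gamma$. Other borrowed ideas are credited where they appear.

\section{Preliminary definitions and results}
\subsection*{Notation}
Throughout, $p$ is an odd prime and $M=|\Gamma|$. The constants implied by $\lesssim$ and $O(\,\cdot\,)$ are absolute unless we say otherwise. We put
\[
 \psi(u)=\min\{u,\ \log p-u\}.
\]

\subsection*{Entropy}
A \emph{variable} is an $\F_p$-valued random variable accompanied by some finitely valued side information. Entropy $\HH$ and mutual information $\II$ are always conditioned on the side information of all the variables involved. Independent variables have independent side information. We write $(X\mid Z)$ for $X$ with $Z$ added to its side information. Fixing the value of the side information produces an ordinary random variable, called a \emph{fibre}. A set is identified with its uniform random variable.

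We write $X^{[m]}$ for a sum of $m$ independent copies of $X$. We write $X^{*m}$ for a sum of $m$ copies which share their side information and are independent once it is fixed. The Ruzsa distance is
\[
 d[X;Y]=\HH(X-Y)-\tfrac12\HH(X)-\tfrac12\HH(Y),
\]
with $X$ and $Y$ taken independent. By averaging, $X$ has a fibre within distance $d[X;X]$ of $X$.

The next facts are in \cite{Tao} and \cite[Appendix A]{GGMT} for ordinary random variables, and extend to variables by averaging. The distance is non-negative and symmetric, it obeys the triangle inequality, and
\[
 |\HH(X)-\HH(Y)|\leq2d[X;Y],\qquad d[X;-Y]\leq3d[X;Y].
\]
For independent $X,Y,Z$,
\begin{equation}\label{eq.KV}
 0\leq\HH(X+Y+Z)-\HH(X+Y)\leq\HH(X+Z)-\HH(X).
\end{equation}
In particular $m\mapsto\HH(X+Y^{[m]})$ is concave. Finally, for any jointly distributed $Z_1,Z_2$ and $B=(Z_1\mid Z_1+Z_2)$, the entropic Balog--Szemer\'edi--Gowers lemma \cite[Lemma A.2]{GGMT} states that
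\begin{equation}\label{eq.BSG}
 \HH(B^{*2})-\HH(B)\leq3\II(Z_1;Z_2)+2\HH(Z_1+Z_2)-\HH(Z_1)-\HH(Z_2).
\end{equation}

\begin{lemma}\label{lem.dep}
Let $T_1,\dots,T_m$ be independent of each other and of the tuple $V=(V_1,\dots,V_m)$, whose entries may be dependent. Then
\[
 \HH\Big(\sum T_i+\sum V_i\Big)-\HH\Big(\sum T_i\Big)\leq\sum\big(\HH(T_i+V_i)-\HH(T_i)\big).
\]
\end{lemma}
\begin{proof}
The left side is $\II(V;\sum(T_i+V_i))$. This is at most $\II(V;(T_i+V_i)_i)=\HH((T_i+V_i)_i)-\sum\HH(T_i)$. Now use subadditivity.
\end{proof}

A \emph{system} is a tuple $\bX=(X_1,\dots,X_N)$ of variables which share their side information and are independent once it is fixed. Independent variables form a system after pooling their side information. Given a basis $L_1,\dots,L_N$ of the linear forms on $\F_p^N$, put
\[
 X_{(i)}=(L_i\bX\mid L_1\bX,\dots,L_{i-1}\bX).
\]
Part (a) below is the fibring inequality of \cite{GGMT}.

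\begin{lemma}\label{lem.chain}
\textup{(a)} If $\bX$ and $\bY$ are independent systems, then
\[
 \II\big(\bX-\bY;L_1\bX\mid L_1(\bX-\bY)\big)+\sum_id[X_{(i)};Y_{(i)}]\leq\sum_id[X_i;Y_i].
\]
\textup{(b)} Suppose that $d[X_i;X]\leq x$ for all $i$, and that the $L_i$ have integer coefficients bounded by $N'$. Then $d[X_{(i)};X]=O_{N,N'}(x)$.
\end{lemma}
\begin{proof}
(a) The entropy $\sum\HH(X_i-Y_i)=\HH(\bX-\bY)$ equals
\[
 \HH(L_1(\bX-\bY))+\II\big(\bX-\bY;L_1\bX\mid L_1(\bX-\bY)\big)+\HH(\bX-\bY\mid L_1\bX,L_1\bY).
\]
By the chain rule, the last term is at least $\sum_{i\geq2}\HH(X_{(i)}-Y_{(i)})$. Also $\sum\HH(X_{(i)})=\sum\HH(X_i)$, and likewise for $\bY$.

(b) Let constants depend on $N,N'$. Write $-L_i\bX$ as a sum of boundedly many terms $\pm X_j$, and apply Lemma \ref{lem.dep} with copies of $X$. With \eqref{eq.KV} this gives
\[
 \HH(X_{(i)})\leq\HH(X-X_{(i)})\leq\HH(X-L_i\bX)\leq\HH(X)+O(x).
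\]
Since $\sum\HH(X_{(i)})\geq N\HH(X)-O(x)$, each $\HH(X_{(i)})$ is also at least $\HH(X)-O(x)$.
\end{proof}

\subsection*{Sumsets and incidences}
We need Ruzsa's inequality $|A-A'||B|\leq|A-B||B-A'|$, and the following form of the Balog--Szemer\'edi--Gowers theorem \cite[Theorem 2.29]{TV}. Suppose that at least $\delta|S|^2$ pairs in $S\times S$ have their difference in a set of size $K|S|$, where $K\geq1$. Then there are $A,A'\subset S$ of size $\gtrsim\delta|S|$ with $|A-A'|\lesssim(K/\delta)^{O(1)}|S|$.

We also need a case of the theorem of Stevens and de Zeeuw \cite[Theorem 4]{SdZ}. Let $A,B\subset\F_p$ have size $N$, and take $n\geq N$ lines, where $Nn\leq cp^2$ for a small absolute constant $c$. Then the lines have $\lesssim N^{5/4}n^{3/4}+n$ incidences with $A\times B$.

\begin{lemma}\label{lem.base}
Let $x\geq1$, and suppose that $d[X;\theta Y]\leq x$ for all $\theta$ in a non-empty set $\Omega\subset\F_p^\times$. Then $\min\{\log|\Omega|,\psi(\HH(X))\}\lesssim x$.
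\end{lemma}
\begin{proof}
We have $d[X;X],d[Y;Y]\leq2x$. So, after enlarging $x$, we may replace $X$ and $Y$ by fibres. Let $\iota(U)$ be minus the logarithm of the probability of the value taken by $U$. Then
\[
 \E\exp\big(\iota(X)-\iota(X-\theta Y)\big)\leq1,\qquad \E\big(\iota(X-\theta Y)-\iota(X)\big)\leq2x .
\]
Hence $\E|\iota(X)-\iota(X-\theta Y)|\lesssim x$, and the same holds with $\iota(Y)$ in place of $\iota(X)$. As $X$ and $Y$ are independent, each of $\iota(X),\iota(Y),\iota(X-\theta Y)$ is within $O(x)$ of $\HH(X)$ in $L^1$.

Suppose that the minimum exceeds $C'x$, with $C'$ large. Shrink $\Omega$ so that $\log|\Omega|=C'x/2+O(1)$. By Markov's inequality there are sets $A,B,S_\theta$ of a common size $N=e^{\HH(X)+O(x)}$ such that, for each $\theta\in\Omega$, at least $e^{-O(x)}N^2$ pairs $(a,b)\in A\times B$ have $a-\theta b\in S_\theta$. These are incidences with $N|\Omega|$ lines, and $N^2|\Omega|\leq cp^2$. Therefore
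\[
 e^{-O(x)}N^2|\Omega|\lesssim N^2|\Omega|^{3/4}+N|\Omega|,
\]
which is false for large $C'$.
\end{proof}

\section{Proof of Theorem \ref{thm.waring}}
The theorem will follow from the next proposition, which is also the core of the proof of Theorem \ref{thm.main}.

\begin{proposition}\label{prop.two}
There is an absolute integer $C_1$ such that the following holds for all integers $n\geq1$. If $d[X_0;2^jX_0]\leq x$ for $0\leq j\leq C_1n$, then some variable $X$ satisfies
\[
 d[X_0;X]\leq C_1x,\qquad d[X;2^jX]\leq x/2\quad\text{for }0\leq j\leq n.
\]
\end{proposition}

\begin{proof}
We may assume that $x>0$, and we measure entropy in units of $x$. Let $\nu$ be a large power of two, and let $1/\eta$ be a much larger integer. In this proof implied constants may depend on $\nu$ but not on $\eta$. The symbols $\approx,\lessapprox,\gtrapprox$ denote relations that hold up to an additive error $O(\eta)$.

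\step{Choosing a nearly extremal pair}
Write $X^{\langle k\rangle}=\pm2^JX$, where the sign and $J\in\{1,\dots,k\}$ are uniformly random and belong to the side information. For a triple $(X,Y,k)$ put $\sg=d[X^{\langle k\rangle};Y]$.

Start with $X=Y=X_0$ and $k=4n\eta^{-3-6/\eta}$, so that $\sg\leq3$ if $C_1$ is large. Whenever there are $X',Y'$ within distance $1/\eta$ of $X$ with $d[X'^{\langle\eta^2k\rangle};Y']<\sg-\eta$, replace $(X,Y,k)$ by $(X',Y',\eta^2k)$. This happens fewer than $3/\eta$ times. From now on $(X,Y,k)$ is the final triple, so that $k\geq4n\eta^{-3}$ and $d[X_0;X]\leq3\eta^{-2}$.

At least three quarters of the $j\in\{1,\dots,k\}$ satisfy $d[2^jX;Y]\leq8\sg$. Every integer of size at most $k/4$ is a difference of two of these, so
\[
 d[X;2^jX]\leq16\sg\qquad\text{for }|j|\leq k/4.
\]
It therefore suffices to show that $\sg\leq1/32$. It also follows that all the variables $\pm2^jX,\pm2^jY$ with $|j|\leq2k$ are within distance $O(1)$ of $X$.

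Put $\tilde X=X^{\langle k\rangle}$ and $\tilde Y=Y^{\langle\eta k\rangle}$. Call a variable \emph{regular} if it arises, as in Lemma \ref{lem.chain}, from $O(1)$ independent copies of $\tilde X$ and $\tilde Y$ and a basis with integer coefficients $O(1)$. If $B$ is regular and $d[A;X]=O(1)$, then
\begin{equation}\label{eq.inv}
 d[A;\pm2^jB]\approx d[A;B]\qquad\text{for }|j|\leq\eta^2k.
\end{equation}
Indeed, multiplying $B$ by $2^j$ amounts to shifting all its exponents $J$ by $j$. This changes their joint law by $O(\eta)$ in total variation, and for fixed exponents the distance is $O(1)$ by Lemma \ref{lem.chain}(b). Changing all the signs does not alter the law. Similar reasoning gives $d[\tilde X;\tilde Y]\approx\sg$. Since no further replacement is possible, \eqref{eq.inv} implies that
\begin{equation}\label{eq.lower}
 d[A;B]\gtrapprox\sg\qquad\text{whenever $B$ is regular and }d[A;X]=O(1).
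\end{equation}

\step{Equality in the fibring inequality}
Let $(A_i)$ be a system of $O(1)$ variables, and let $B_i$ be independent regular variables with $d[A_i;B_i]\approx\sg$. Take a basis with integer coefficients $O(1)$. Every $B_{(i)}$ is regular, so \eqref{eq.lower} applies to each distance on the left of Lemma \ref{lem.chain}(a). Hence
\begin{equation}\label{eq.tight}
 d[A_{(i)};B_{(i)}]\approx\sg\ \text{ for all }i,\quad\text{and the information term is }\approx0.
\end{equation}

Let $W=\tilde X+\tilde Y$. Applying \eqref{eq.tight} to $(\tilde X,\tilde Y)$ and $(\tilde Y,\tilde X)$ gives $d[W;W]\approx\sg$. Now let $B$ be any regular variable formed from independent copies of $W$. By \eqref{eq.tight} again, $d[B;B]\approx\sg$. Each $B^{[m]}$ is of the same kind and is symmetric under change of sign. So, for powers of two $m=O(1)$,
\begin{equation}\label{eq.log}
 \HH(B^{[m]})\approx\HH(B)+\sg\log_2m.
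\end{equation}

Next apply \eqref{eq.tight} with the $A_i$ eight copies of $B$ sharing their side information, and the $B_i$ eight independent copies. This gives $d[B^{*8};B^{[8]}]\approx\sg$, and so $\HH(B^{*8})\gtrapprox\HH(B)+\sg$ by \eqref{eq.log}. Using \eqref{eq.KV} in each fibre, we obtain
\begin{equation}\label{eq.self}
 \HH(B^{*2})-\HH(B)\gtrapprox\sg/7.
\end{equation}

\step{A lower bound for a weighted sum}
Take independent copies $W_\omega$ of $W$, indexed by $\omega\in\{0,1\}^\nu$, and put
\[
 S=\sum_\omega W_\omega,\qquad U_i=\sum_{\omega:\,\omega_i=1}W_\omega,\qquad b(q)=\HH(U_1+\dots+U_q\mid S).
\]
Fix $i$. Apply \eqref{eq.tight} to $\bX=(W_\omega)_{\omega_i=1}$ and $\bY=(-W_\omega)_{\omega_i=0}$, matched along the $i$th direction, with $L_1$ the sum of the coordinates. We find that $\II(\bX-\bY;U_i\mid S)\approx0$. Each $U_{i'}$ with $i'\neq i$ is a function of $\bX-\bY$, so
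\[
 \II\big(U_i;(U_{i'})_{i'\neq i}\mid S\big)\approx0\qquad\text{for every }i.
\]

Let $2q\leq\nu$, and put $Z_1=U_1+\dots+U_q$ and $Z_2=U_{q+1}+\dots+U_{2q}$. The chain rule gives $\II(Z_1;Z_2\mid S)\approx0$. The forms $S$, $Z_1+Z_2$ and $Z_1$ are linearly independent, so \eqref{eq.self} applies to $B=(Z_1\mid Z_1+Z_2,S)$. Using \eqref{eq.BSG} conditionally on $S$, we get
\[
 2b(2q)-2b(q)\gtrapprox\sg/7.
\]
Also $b(1)=2\HH(U_1)-\HH(S)\approx\HH(S)-2\sg$, by \eqref{eq.log}. Summing over dyadic $q$ gives
\begin{equation}\label{eq.blow}
 b(\nu)\gtrapprox\HH(S)+\big(\tfrac1{14}\log_2\nu-2\big)\sg.
\end{equation}

\step{An upper bound from binary expansions}
Let $r$ be the least power of two exceeding $\log_2\nu$. Expanding each $|\omega|=\sum\omega_i$ in base two gives
\[
 U_1+\dots+U_\nu=\sum_\omega|\omega|W_\omega=\sum_{j<r}2^jS_j,
\]
where each $S_j$ is a subsum of $S$. Let $T$ be an independent copy of $S^{[r]}$. By \eqref{eq.inv}, concavity and \eqref{eq.log},
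\begin{align*}
 \HH(T+2^jS_j)-\HH(T)&\leq\HH(T+2^jS)-\HH(T)\approx\HH(S^{[r+1]})-\HH(S^{[r]})\\
 &\leq\tfrac2r\big(\HH(S^{[r]})-\HH(S^{[r/2]})\big)\approx2\sg/r.
\end{align*}
Lemma \ref{lem.dep}, applied with $r$ copies of $T$, now yields
\[
 b(\nu)\leq\HH\Big(\sum_{j<r}2^jS_j\Big)\lessapprox\HH(S^{[r^2]})+2\sg\approx\HH(S)+(2\log_2r+2)\sg.
\]
Fix $\nu$ so large that $\frac1{14}\log_2\nu\geq2\log_2r+5$. Comparison with \eqref{eq.blow} shows that $\sg=O(\eta)$. Taking $\eta$ small finishes the proof.
\end{proof}

Iterating the proposition $i$ times gives the following. If $d[X;2^jX]\leq x$ for $0\leq j\leq C_1^i$, then there is a variable $Z$ with
\begin{equation}\label{eq.iterate}
 d[X;Z]\lesssim x,\qquad d[Z;Z]\leq2^{-i}x.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm.waring}]
Let $X$ be a sum of $m$ independent uniform elements of $\Gamma$. Then $2X$ has the same law as $X$, so \eqref{eq.iterate} holds with $x=d[X;X]$ for every $i$. Pass to fibres and let $i\to\infty$. By compactness there is a random variable $Z$ with $d[X;Z]\lesssim x$ and $d[Z;Z]=0$. Such a $Z$ is uniform on a coset of an additive subgroup, so $\psi(\HH(Z))=0$. It follows that
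\[
 \HH(X^{[2]})-\HH(X)\geq\tfrac13d[X;X]\gtrsim\psi(\HH(X)).
\]
After $O(\log(2/\ka))$ doublings of $m$ we reach $\HH(X)\geq\frac45\log p$. The $m$-fold sumset $A$ of $\Gamma$ then has more than $p^{3/4}$ elements. By \cite{HI}, such a set satisfies $\F_p^\times\subset AA+AA$. So $2m^2$ summands suffice.
\end{proof}

\section{Three further lemmas}
The first lemma controls a sum of $2^K$ dilates at a cost linear in $K$. Its proof uses a random walk between sums and fibres, as in Ar\i kan's channel polarisation \cite{Ari}.

\begin{lemma}\label{lem.tensor}
Let $\La>0$, let $\theta_1,\dots,\theta_K\in\F_p^\times$, and let $\Omega\subset\F_p^\times$ be non-empty. Suppose that $d[X_0;-\theta_kX_0]\leq\La$ for all $k$, and that $d[X_0;gX_0]\leq\La$ for all $g\in\Omega$. Put $R=100K\La$. Then there is a variable $X$ such that
\begin{enumerate}
\item[(i)] $|\HH(X)-\HH(X_0)|\leq R$;
\item[(ii)] $d[X;gX]\leq R$ for at least half of the $g\in\Omega$;
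\item[(iii)] for independent copies $X_I$ of $X$,
\[
 \HH\Big(\sum_{I\subset\{1,\dots,K\}}\Big(\prod_{k\in I}\theta_k\Big)X_I\Big)\leq\HH(X)+R.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For a tuple $V=(v_i)$ of non-zero elements, let $VX=\sum v_iX_i$ with independent copies $X_i$, and put $h_X(V)=\HH(VX)-\HH(X)\geq0$. Given $\theta$, put $X^+=X_1+\theta X_2$ and $X^-=(X_1\mid X^+)$. Then $\HH(X^\pm)=\HH(X)\pm h_X(1,\theta)$. By the chain rule, $2\HH(VX)\geq\HH(VX^+)+\HH(VX^-)$, and hence
\begin{equation}\label{eq.super}
 h_{X^+}(V)+h_{X^-}(V)\leq2h_X(V).
\end{equation}
Let $V_k$ be the tuple of the $2^k$ subproducts of $\theta_1,\dots,\theta_k$.

We run a process with state $(X,k)$, starting from $(X_0,0)$. In a given state, form $X^\pm$ with $\theta=\theta_{k+1}$, and put
\[
 a=h_X(V_k),\qquad b=h_X(1,\theta_{k+1}),\qquad \Delta=h_{X^+}(V_k)-a.
\]
If $\Delta\leq b+\La$, we \emph{advance}, which means increasing $k$ by one. The new value of $a$ is $a+\Delta+b$, so $a$ grows by at most $2b+\La$. Otherwise we \emph{move}, which means replacing $X$ by $X^+$ or $X^-$ with equal probability. We stop when $k=K$ or $a>R$.

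For each fixed $V$, \eqref{eq.super} says that $h_X(V)$ is a non-negative supermartingale. Let $Q$ be the sum of $2b+\La$ over all advances. By optional stopping, $\E Q\leq3K\La$. As $a$ does not increase on average in a move, the probability that it ever exceeds $R$ is at most $3K\La/R=0.03$.

Let $\varphi(a)=4Ra-a^2$ for $a\leq2R$, and let $\varphi$ be constant thereafter. An advance increases $\varphi(a)$ by at most $4R(2b+\La)$. In a move, $a$ becomes $a+\Delta\leq2R$ or at most $a-\Delta$, so $\varphi(a)$ falls by at least $\Delta^2$ on average. Since $\varphi$ starts at $0$ and is non-negative,
\[
 \E\sum_{\text{moves}}\Delta^2\leq4R\,\E Q\leq0.12R^2.
\]
Every move has $\Delta>\La$, so the process stops almost surely. Moreover $\HH(X)$ is a martingale whose jumps have size $b<\Delta$. Hence (i) fails at the end with probability at most $0.12$.

Finally, the average of $d[X;gX]=h_X(1,-g)$ over $g\in\Omega$ ends above $4\La$ with probability at most $1/4$. With positive probability none of the three failures occurs.
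\end{proof}

The second lemma is an approximate relative of the theorem of Bergman and Lenstra \cite{BL} on subgroups close to all their conjugates. The \emph{density} of $\Omega\subset\Gamma$ is $|\Omega|/M$.

\begin{lemma}\label{lem.median}
There is an absolute constant $C_2$ with the following property. Let $t\geq2$, with $\log p\leq t\log M$ and $\log M\geq t^{C_2}$, and let $R\geq\log M$. Suppose that $d[Z;Z]\leq t^{-C_2}\log M$, and that $d[Z;gZ]\leq R$ on a set of $g\in\Gamma$ of density at least $M^{-t^{-C_2}}$. Then $\psi(\HH(Z))\lesssim R$.
\end{lemma}
\begin{proof}
Put $m=2^8$. Say that a pair $(X,Y)$ has \emph{type} $(x,r,\delta)$ if $d[X;X],d[Y;Y]\leq r$, and $d[X;gY]\leq x$ on a set of density at least $\delta$. Suppose that $x\geq3mr$ and $\delta\leq1/2$. We claim that there is a pair $(X',Y')$ of type $((1-1/m)x,mr,\delta^{2m})$ with $\HH(X')=\HH(X)+O(x)$.

Choose $g,g_1,\dots,g_m\in\Gamma$ independently and uniformly. With probability at least $\delta^m$ we have $d[g_iX;gY]\leq x$ for all $i$. Assume this event. Let $\bX$ consist of independent copies of $g_1X,\dots,g_mX$, and let $\bY$ consist of $m$ independent copies of $Y$. Take $L_1$ to be the sum of the coordinates, and the other $L_i$ to be coordinates. By Lemma \ref{lem.chain}(a), either
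\begin{equation}\label{eq.alt1}
 d[X_{(i)};gY_{(i)}]\leq(1-1/m)x\qquad\text{for some }i\geq2,
\end{equation}
or $d[L_1\bX;gY^{[m]}]\leq2x$. In the second case
\[
 \HH(L_1\bX)\leq\HH(Y)+3mr+4x\leq\HH(X)+7x.
\]
Now form $L_1\bX$ by adding in pairs along a binary tree of depth $8$. At each node,
\[
 \HH(A+B)=\tfrac12\HH(A)+\tfrac12\HH(B)+d[A;-B].
\]
Averaging over the tree, we find sums $A,B$ over two disjoint blocks of indices with
\begin{equation}\label{eq.alt2}
 d[A;-B]\leq7x/8.
\end{equation}

By Lemma \ref{lem.chain}(b), the variables in \eqref{eq.alt1} and \eqref{eq.alt2} have entropy $\HH(X)+O(x)$. By Lemma \ref{lem.chain}(a), each has distance at most $mr$ from itself. There are fewer than $2m$ alternatives, so one of them occurs with probability at least $\delta^m/2m\geq\delta^{2m}$.

If it is of the form \eqref{eq.alt1}, the claim follows on fixing suitable $g_i$. If it is of the form \eqref{eq.alt2}, first multiply all the $g_i$ in the second block by a new uniform element $g'$. This preserves their joint law. Then fix suitable $g_i$ and let $g'$ vary. This proves the claim.

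The lemma is trivial if $R>t\log M$. Otherwise apply the claim repeatedly, starting from $(Z,Z)$, until $x\leq c\log M$, where $c$ is a small absolute constant. This takes $O(\log t)$ rounds, so $r$ and $\log(1/\delta)$ are multiplied by $t^{O(1)}$. If $C_2$ is large, the hypotheses of the claim hold throughout, and at the end $\delta\geq M^{-1/2}$ and $x\geq1$. Lemma \ref{lem.base} then shows that the final pair has $\psi(\HH(X))\lesssim x$. The total change in entropy is a geometric series with sum $O(R)$.
\end{proof}

The third lemma converts an additive relation into powers of $2$. For an integer polynomial $P$, let $\|P\|$ be the sum of the absolute values of its coefficients.

\begin{lemma}\label{lem.carry}
Let $v=(v_1,\dots,v_r)\in\F_p^r$, let $\epsilon_i\in\{\pm1\}$, and let $\ell>2r$ be prime. Suppose that $\sum\epsilon_iv_i=0$ and $\sum\epsilon_iv_i^\ell\neq0$. Then for every $n\geq1$ there is $u\in\F_p^\times$ such that each of $u,2u,\dots,2^nu$ equals $P(v)$ for some $P\in\Z[x_1,\dots,x_r]$ with
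\[
 \deg P\leq n\ell,\qquad\|P\|\leq1+2\ell r^\ell(n\ell+1)^r.
\]
\end{lemma}
\begin{proof}
Put $w=\sum\epsilon_ix_i$ and $z=\sum\epsilon_ix_i^\ell$. The polynomial $y=(z-w^\ell)/\ell$ has integer coefficients, and $\|y\|\leq r^\ell$. In $\F_p$ we have $\ell y(v)=z(v)\neq0$.

Given $P$, round its coefficients towards zero to write $P=\ell P'+P''$, where $\|P'\|\leq\|P\|/\ell$ and the coefficients of $P''$ are less than $\ell$ in size. Put $P^*=P'z+P''y$. Then $P^*(v)=y(v)P(v)$ and $\deg P^*\leq\deg P+\ell$. If $\deg P\leq n\ell$, we also have
\[
 \|P^*\|\leq\tfrac12\|P\|+\ell r^\ell(n\ell+1)^r.
\]
Apply this operation $n$ times to the constant polynomial $2^j$, and take $u=y(v)^n$.
\end{proof}

\section{Proof of Theorem \ref{thm.main}}
\step{Reduction to growth of the spectrum}
We may assume that $p^\tau>2$. Put $t=2/\ka$, and define
\[
 F(x)=\big|\E_{g\in\Gamma}\,e_p(gx)\big|^2,\qquad S(\alpha)=\{x\in\F_p:F(x)\geq\alpha\}.
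\]
The sets $S(\alpha)$ are $\Gamma$-invariant, and $|S(\alpha)|\leq p/(\alpha M)$ by Parseval's identity. Since $F$ is an average of additive characters, H\"older's inequality shows that independent copies of any random variable $Z$ satisfy
\begin{equation}\label{eq.pos}
 \E F(Z_1-Z_2+\dots+Z_{2s-1}-Z_{2s})\geq(\E F(Z))^{2s}.
\end{equation}

\begin{claim}\label{claim.growth}
There is an absolute constant $C_3$ such that the following holds. Suppose that $\alpha\leq1/2$, that $\alpha^{t^{C_3}}\geq1/M$, and that $S(\alpha)\neq\{0\}$. Put $\Psi=\psi(\log|S(\alpha)|)$. Then $\Psi\geq\frac12\log M$, and
\[
 \log|S(\alpha^{3t})|-\log|S(\alpha)|\gtrsim\frac{\sqrt{\Psi\log M}}{\log t}.
\]
\end{claim}

Let us deduce the theorem. If it fails, then $S(\alpha_0)\neq\{0\}$ for $\alpha_0=p^{-2\tau}$. Put
\[
 \alpha_i=\alpha_0^{(3t)^i},\qquad x_i=\frac{\log|S(\alpha_i)|}{\log M},\qquad t_0=\frac{\log p}{\log M}\leq t.
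\]
For as long as the claim applies, $\frac12\leq x_i\leq t_0-\frac12$ and
\[
 x_{i+1}-x_i\gtrsim\frac{\sqrt{\min\{x_i,t_0-x_i\}}}{\log t}.
\]
This can last for only $O(\sqrt t\log t)$ values of $i$. But the claim applies whenever $2\tau(3t)^it^{C_3+1}\leq1$. If the constant $C$ in the definition of $\tau$ is large, we have a contradiction.

It remains to prove the claim. The constant $C_3$ is chosen last, and no implied constant depends on it. Note that $M\geq2^{t^{C_3}}$. The bound on $\Psi$ follows from $M\leq|S(\alpha)|\leq p/(\alpha M)$.

\step{Finding a set with many good dilates}
Write $S=S(\alpha)$ and $S'=S(\alpha^{3t})$, and put
\[
 \La=\log(|S'|/|S|)+3t\log(1/\alpha).
\]
By \eqref{eq.pos}, a proportion at least $\alpha^2/2$ of the pairs in $S\times S$ have their difference in $S'$. The Balog--Szemer\'edi--Gowers theorem and Ruzsa's inequality give $A\subset S$ with
\[
 |A|\geq\alpha^{O(1)}|S|,\qquad|A-A|\leq e^{O(\La)}|A|.
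\]
Ruzsa's inequality with $B=A\cap\theta A$ shows that, for $\theta\neq0$,
\begin{equation}\label{eq.overlap}
 |A\cap\theta A|\geq e^{-O(\La)}|A|\quad\Longrightarrow\quad d[A;\theta A]\lesssim\La.
\end{equation}
As $S$ is a union of $\Gamma$-orbits, $\E_{g\in\Gamma}|A\cap gA|\geq|A|^2/|S|$. Hence there is $\Omega\subset\Gamma$, of density $\delta\geq\alpha^{O(1)}$, with
\[
 d[A;gA]\lesssim\La\qquad\text{for all }g\in\Omega.
\]

Lemma \ref{lem.base} gives $\La\gtrsim\log M$. In particular, for large $C_3$ we have $\log(|S'|/|S|)\geq\La/2$. So it suffices to prove that
\begin{equation}\label{eq.goal}
 \Psi\lesssim\frac{\La^2\log^2t}{\log M}.
\end{equation}
We may assume that $\La\leq c\Psi$ for a small absolute constant $c$, as otherwise \eqref{eq.goal} is clear.

\step{Finding an additive relation}
Put $i_0=\lceil(C_2+1)\log_2t\rceil$ and $n=C_1^{i_0}$. Let $D=t^{O(1)}$ be a power of two exceeding $n\ell$ for each of the first $10t$ primes $\ell$.

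We first use a device of Croot, Ruzsa and Schoen \cite{CRS} to control powers. Choose $a_j\in\Gamma$ at random for each $j\geq0$ with $2^j<D$, and let
\[
 U=\{u\in\Gamma:a_ju^{2^j}\in\Omega\text{ for all }j\}.
\]
For some choice, $U$ has density at least $\delta^{\log_2D}\geq\alpha^{O(\log t)}$. By the triangle inequality,
\begin{equation}\label{eq.powers}
 d[A;(u/u')^{2^j}A]\lesssim\La\qquad\text{for }u,u'\in U\text{ and }2^j<D.
\end{equation}

Let $s\leq t$ be a positive integer, and put $\beta=\alpha^{2s}/3\geq\alpha^{3t}$. For $\bu\in\Gamma^{2s}$ write
\[
 w_\ell(\bu)=\sum_{i=1}^{2s}(-1)^iu_i^\ell.
\]
For each $a\in A$, \eqref{eq.pos} gives $\E_{\bu\in U^{2s}}F(w_1(\bu)a)\geq3\beta$. So there is a set $\mathcal T\subset U^{2s}$ of relative density at least $\beta$ such that every non-zero $\theta\in\Theta:=w_1(\mathcal T)$ satisfies $|\theta A\cap S'|\geq\beta|A|$.

We have $\beta\geq e^{-\La}$ and $|S'|\leq e^{O(\La)}|A|$. Suppose that $\Theta\neq\{0\}$. By Cauchy--Schwarz, there is a non-zero $\theta'\in\Theta$ such that
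\[
 |\theta A\cap\theta'A|\geq e^{-O(\La)}|A|
\]
for at least $e^{-O(\La)}|\Theta|$ non-zero $\theta\in\Theta$. Apply \eqref{eq.overlap} and Lemma \ref{lem.base} to the ratios $\theta/\theta'$. Since $\La\leq c\Psi$, we conclude that $\log|\Theta|\leq C_4\La$. Here $C_4$ is absolute, and in particular independent of $s$. We now fix
\[
 s=\lceil C_4\La/\log M\rceil.
\]
Then $s\lesssim\La/\log M$ and $|\Theta|\leq M^s$. Also $s\leq t$, provided that $c$ is small.

Let $\ell_1<\dots<\ell_{2s}$ be the first $2s$ primes above $8s$. By Chebyshev's bound, $\ell_{2s}\lesssim s\log(2s)$. The Jacobian determinant of $(w_{\ell_1},\dots,w_{\ell_{2s}})$ is a non-zero polynomial over $\F_p$ of degree at most $2s\ell_{2s}$. By the Schwartz--Zippel lemma it vanishes on a subset of $\Gamma^{2s}$ of density at most $M^{-1/2}$. On the other hand, $\mathcal T$ has density at least $\alpha^{O(t\log t)}\geq M^{-1/4}$ in $\Gamma^{2s}$.

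So $w_1$ is constant on some set of at least $M^{s/2}$ points of $\mathcal T$ at which the Jacobian is non-zero. By B\'ezout's theorem, at most $\ell_1\cdots\ell_{2s}<M^{s/2}$ of these points can share the values of all the $w_{\ell_j}$. We therefore find $\bu,\bu'\in U^{2s}$ and $\ell\in\{\ell_1,\dots,\ell_{2s}\}$ with
\[
 w_1(\bu)=w_1(\bu'),\qquad w_\ell(\bu)\neq w_\ell(\bu').
\]
Divide the $r=4s$ coordinates of $\bu$ and $\bu'$ by a fixed element of $U$, and call the results $v_1,\dots,v_r$. They satisfy the hypotheses of Lemma \ref{lem.carry}. By \eqref{eq.powers}, they also satisfy $d[A;v_i^{2^j}A]\lesssim\La$ whenever $2^j<D$.

\step{Obtaining invariance under powers of $2$}
Let $m$ be the least power of two exceeding the bound for $\|P\|$ in Lemma \ref{lem.carry}. Then $\log m\lesssim s\log^2t$. Form a list $\theta_1,\dots,\theta_K$ consisting of the elements $v_i^{2^j}$ with $2^j<D$, the element $-1$, and $2\log_2m$ copies of $1$. Thus $K\lesssim s\log^2t$.

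Apply Lemma \ref{lem.tensor} to $A$, to this list and to $\Omega$. It provides a variable $X$ satisfying (i)--(iii), with
\begin{equation}\label{eq.R}
 \log M\lesssim R\lesssim K\La\lesssim\frac{\La^2\log^2t}{\log M}.
\end{equation}

Call $\mu=\pm v_1^{e_1}\cdots v_r^{e_r}$, with $0\leq e_i<D$, a \emph{monomial}. The sum $T$ in (iii) consists of $m^2$ independent copies of $\mu X$ for each choice of sign and exponents. Write $T=T_1+\dots+T_m$, where each $T_i$ has $m$ of these copies for each choice.

Removing $m$ copies of $\mu X$ from $T_i$ leaves entropy at least $\HH(X)$, whereas $\HH(T_i)\leq\HH(X)+R$. By concavity,
\[
 \HH(T_i+\mu X)-\HH(T_i)\leq R/m.
\]
Let $\theta\neq0$ be a sum of at most $m$ monomials. Then Lemma \ref{lem.dep} gives
\[
 \HH(T+\theta X)\leq\HH(T)+R\leq\HH(X)+2R.
\]
As $T$ contains a copy of $X$, it follows that $d[X;-\theta X]\leq2R$. By Lemma \ref{lem.carry} this applies to $\theta=u,2u,\dots,2^nu$. The triangle inequality yields
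\[
 d[X;2^jX]\leq4R\qquad\text{for }0\leq j\leq n.
\]

\step{Conclusion}
We show that $\Psi\lesssim R$. This is trivial if $4R>\log p$, so suppose otherwise. By \eqref{eq.iterate} there is a variable $Z$ with
\[
 d[X;Z]\lesssim R,\qquad d[Z;Z]\leq2^{-i_0}\log p\leq t^{-C_2}\log M.
\]
By (ii) and the triangle inequality, $d[Z;gZ]\lesssim R$ for at least half of the $g\in\Omega$. If $C_3$ is large, then Lemma \ref{lem.median} applies, with a constant multiple of $R$ in place of $R$. It gives $\psi(\HH(Z))\lesssim R$.

By (i) we have $\HH(Z)=\log|S|+O(R)$. Hence $\Psi\lesssim R$, and \eqref{eq.goal} follows from \eqref{eq.R}. This proves Claim \ref{claim.growth} and Theorem \ref{thm.main}. \qed

\begin{proof}[Proof of Corollary \ref{cor.asym}]
Put $A'=A\Gamma$ and $f(x)=|A'\cap(A'+x)|$. The function $f$ is $\Gamma$-invariant and has non-negative Fourier coefficients. Averaging $f(gx)$ over $g\in\Gamma$ and using Theorem \ref{thm.main}, we get
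\[
 f(x)\leq|A'|^2/p+2p^{-\tau}|A'|\qquad\text{for }x\neq0.
\]
By Cauchy--Schwarz,
\[
 \frac{|A|^2}{|A+B|}\leq\E_{b,b'\in B}f(b-b')\leq|A'|\Big(\frac1{|B|}+\frac{|A'|}p+2p^{-\tau}\Big).\qedhere
\]
\end{proof}

\end{document}
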